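\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\bpa}{\bar\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lap}{\lessapprox}

\begin{document}

\title{Global existence for quasilinear wave equations with the weak null condition close to Kerr}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove small data global existence and decay for quasilinear wave equations that satisfy only the weak null condition, on Schwarzschild and on Kerr with small angular momentum. An example is $\Box_{g_K}u=u\,\pa_t^2u$. No condition is imposed on the component of the metric that bends the outgoing light cones.
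\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study a class of quasilinear wave equations on a slowly rotating Kerr black hole $g_K$. The model case is
\begin{equation}\label{model}
\Box_{g_K}u=u\,\pa_t^2u .
\end{equation}
These equations violate the null condition, and their light cones drift away from those of the background. On Minkowski space, Alinhac and Lindblad proved that small solutions are nevertheless global. We show that this remains true on the black hole.

Section 1 contains the statement and the main ideas, and Section 2 the setup and the known estimates that we use. In Section 3 we prove pointwise decay, and in Section 4 we sharpen it close to the light cone. Section 5 contains the main linear estimate. In Section 6 we bound the higher order energies and finish the proof.

\subsection{Statement of the result and history}

\subsubsection{Assumptions on the equation}
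We normalize the mass to be $1$ and use coordinates $(t,x)$, $r=|x|\ge r_e$, that extend across the event horizon; see Section \ref{sec:coord}. The unknown $u$ may be scalar or vector valued. For $c$ near the origin of its target space, let $g_c$ be a stationary Lorentzian metric, with $g_0=g_K$, and let $Q^{\alpha\beta}(c,x)$ be bilinear maps. We assume that these are smooth and
\begin{equation}\label{symb}
|\pa_c^j\pa_x^k g_c^{\alpha\beta}|+|\pa_c^j\pa_x^kQ^{\alpha\beta}|\le C_{jk}\,r^{-|k|}.
\end{equation}
We consider
\begin{equation}\label{eq}
(\Box_{g_c}u)\big|_{c=u}=Q^{\alpha\beta}(u,x)(\pa_\alpha u,\pa_\beta u),\qquad (u,\pa_tu)|_{t=0}=(u_0,u_1).
\end{equation}
Thus the coefficients of $\Box_{g_c}$ are computed first and then evaluated at $c=u$. For constant coefficient metrics the left side is $g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u$. The only structural assumption concerns $Q$. With $q=t-r$ and $q_\alpha=\pa_\alpha q$, we require
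\begin{equation}\label{null}
|q_\alpha q_\beta\, Q^{\alpha\beta}(0,x)|\le Cr^{-1}.
\end{equation}

\subsubsection{The global existence theorem}

\begin{theorem}\label{main}
There are $a_0>0$ and an integer $N$ with the following property. Let $|a|\le a_0$, assume \eqref{symb} and \eqref{null}, and fix $R,\delta>0$. If $u_0,u_1$ are smooth and supported in $r\le R$, and $\ep_0=\|u_0\|_{H^{N+1}}+\|u_1\|_{H^N}$ is sufficiently small, then \eqref{eq} has a unique smooth solution on $\{t\ge0,\ r\ge r_e\}$. It satisfies
\[
|u|\les\ep_0(1+t)^{-1+\delta},\qquad |\pa u|\les\ep_0(1+t)^{-1},
\]
and $|\pa u|\les\ep_0(1+t)^{-3/2+\delta}$ for $r\le t/2$.
\end{theorem}

\begin{remark}
To obtain \eqref{model}, let $\hat g_c^{-1}=g_K^{-1}-c\,\pa_t\otimes\pa_t$, $\Theta=(\det g_K/\det\hat g_c)^{1/2}$ and $g_c=\Theta\hat g_c$. Then $\Box_{g_c}=\Theta^{-1}(\Box_{g_K}-c\,\pa_t^2)$, and we take $Q=0$.
\end{remark}

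\begin{remark}
We do not treat the full range $|a|<1$. Smallness of $a$ enters through the estimates quoted in Section \ref{sec:known}, and again in Proposition \ref{lin} and Lemma \ref{reg}.
\end{remark}

\subsubsection{The history}
On Minkowski space, global existence for $\pa_t^2u=c(u)^2\Delta u$ is due to Lindblad \cite{L92} for radial data and to Alinhac \cite{A} in general. Lindblad \cite{L08} treated $g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=0$, which is the basic quasilinear example of the weak null condition of \cite{LR}. Keir \cite{K} considered a large class of systems. The asymptotics were studied in \cite{DP,Y,LOY}. In particular, Luk, Oh and Yu \cite{LOY} showed that the late time behavior is a continuous superposition of decay rates.

On slowly rotating Kerr, semilinear equations with the null condition were treated by Luk \cite{Luk}. Lindblad and Tohaneanu \cite{LT18,LT20} proved global existence for $\Box_{g(u,t,x)}u=0$; see also \cite{Lo}. They assume that the component $h^{\underline L\underline L}$ of the perturbation decays faster than $u$, which excludes the behavior of \eqref{model}. In \cite{LT24} they solved a semilinear weak null system, and remarked that quasilinear terms may be added if that component vanishes. Dafermos, Holzegel, Rodnianski and Taylor \cite{DHRT1,DHRT2} reach all $|a|<1$, for metrics equal to Kerr at large $r$ and semilinear terms with the null condition. Hintz \cite{H1} gives a general linear theory for $|a|<1$, and applies it to quasilinear equations with spatially compact metric perturbations. The proofs of Kerr stability \cite{KSz,H2,Sz} control the outgoing cones through the choice of gauge, a freedom that \eqref{eq} does not have. To our knowledge, global existence for \eqref{model} was open even on Schwarzschild.

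\subsection{The heuristics}
This subsection is formal and is not used in the proofs.

\subsubsection{Close to the light cone}
Let $u$ be scalar, and suppose that $q_\alpha q_\beta\,\pa_cg_c^{\alpha\beta}$ and $q_\alpha q_\beta Q^{\alpha\beta}$ at $c=0$ have limits $H(\omega)$ and $n(\omega)$ as $r\to\infty$. Writing $u\approx r^{-1}U(s,q,\omega)$ with $s=\log t$ gives
\[
2\pa_s\pa_qU=H\,U\pa_q^2U-n\,(\pa_qU)^2 .
\]
If $n\ne0$, then $\pa_qU$ solves a Riccati equation along the characteristics and blows up. If $n=0$ it is constant along them. So \eqref{null} is the weak null condition for \eqref{eq}, and $H$ is arbitrary. When $H\neq0$ the characteristics can focus at a rate $t^{C\ep}$, and one expects no better than $u=O(t^{-1+C\ep})$, even for bounded $r$.

\subsubsection{Close to the trapped set}
The perturbation $h=g_u^{-1}-g_K^{-1}$ is therefore not expected to be integrable in time at the trapped set, as the estimates in \cite{MTT,DHRT1,DHRT2,MS} require. The way out is the observation of Lindblad and Tohaneanu \cite{LT20} that the Morawetz multiplier vanishes on the trapped set. The errors it creates contain a factor that is controlled by the degenerate local energy, so $h$ enters quadratically. It then suffices that $|h|^2+|\pa h|^2+|\pa_th|$ be integrable.

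We show that our solutions fit this pattern. Near the black hole the slowly decaying part of $u$ is almost constant in space and time, so $\pa u$ is integrable although our bound for $u$ is not. This also controls the first order terms by which the linearization of \eqref{eq} differs from a geometric wave equation.

\subsection{The proof}
We assume that the energies grow at most like $t^\eta$. This gives a weak pointwise bound, which we improve to $t^{-1+C\eta}$ by the method of \cite{MTT,LT24}, combining the flat fundamental solution with local energy decay on Kerr. Integration along the curved characteristics, as in \cite{L08}, replaces $\eta$ by $C\ep$ in the weak bound. We then run the improvement a second time.

To recover the energies we combine the estimate of \cite{LT20} in $r\le t/2$ with a global weighted energy identity. The weight and the accompanying Poincar\'e inequality are versions of those in \cite{L08}, which build on Alinhac's ghost weight. The two estimates can be coupled because the multiplier is within $\sigma\ll1$ of a Killing field, so that the local energy enters the identity with a small constant.

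\section{The setup and known local energy estimates}

\subsection{The coordinates and vector fields}\label{sec:coord}
We use the time and angular coordinates of \cite[Section 2.1]{LT20}, writing $t$ for their $\tilde t$. The slices $t=\mathrm{const}$ are spacelike, $\pa_t$ is Killing, and $g_K$ depends smoothly on $a$. Our $r$ is an increasing function of the Boyer--Lindquist radius $r_{BL}$. It equals $r_{BL}$ for $r\le10$ and $r_{BL}+2\log(r_{BL}-2)$ for large $r$. This change preserves the symbol bounds and norms below. We put $x=r\omega$ and $r_e=2-\delta_0$, where $\delta_0$ is fixed in Lemma \ref{reg}. The boundary $r=r_e$ is spacelike, and no boundary condition is needed.

Let $\Box$ be the flat d'Alembertian and $\ell=\log(1+r)$. From the form of the Kerr metric,
\begin{equation}\label{P0}
P_0:=|g_K^{tt}|^{-1}\Box_{g_K}=\Box+k^\omega(r)\Delta_\omega+k^{\alpha\beta}\pa_\alpha\pa_\beta+k^\alpha\pa_\alpha,
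\end{equation}
where $k^\omega$, $k^{\alpha\beta}$, $k^\alpha$ are stationary symbols of size $r^{-3}\ell$, $r^{-2}$, $r^{-2}\ell$. Absorbing the factor $|g_K^{tt}|^{-1}$ into $Q$, we write \eqref{eq} as
\begin{equation}\label{P}
Pu=Q^{\alpha\beta}(\pa_\alpha u,\pa_\beta u),\qquad P=P_0+h^{\alpha\beta}(u,x)\pa_\alpha\pa_\beta+h^\alpha(u,x)\pa_\alpha .
\end{equation}
Here $h^{\alpha\beta}$ and $h^\alpha$ are symbols of order $0$ and $-1$ in $x$ that vanish at $u=0$. If $g$ denotes the spacetime metric $g_{u(t,x)}$, then
\begin{equation}\label{Pg}
\Box_g=|g_K^{tt}|P+O(|\pa u|)\pa .
\end{equation}

We translate time so that the data are given at a large time $t_0\ge100$. Since $g_K^{-1}(dq,dq)=O(r^{-2})$, finite speed of propagation shows that $u$ is supported in $q\ge1$ if $t_0$ is large in terms of $R$. All functions that we estimate are supported there. We set $d=\min(r,q)$.

Let $\Omega$ denote the rotations and $S=t\pa_t+r\pa_r$. For $I=(i,j,k)$ put
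\[
\psi_I=\pa^i\Omega^jS^k\psi,\qquad |I|=|i|+10|j|+20k,\qquad \psi_{\le n}=(\psi_I)_{|I|\le n}.
\]
We call $I$ \emph{temporal} if $\pa^i$ is a power of $\pa_t$. Since $\Box S=(S+2)\Box$, it follows from \eqref{P0} that
\begin{equation}\label{comm1}
|((P_0-\Box)\psi)_{\le n}|\les r^{-2}\ell\,|\pa\psi_{\le n+10}|,
\end{equation}
and that for temporal $I$
\begin{equation}\label{comm2}
P_0\psi_I=\pa^i\Omega^j(S+2)^kP_0\psi+\mathcal R_I\psi .
\end{equation}
Here $\mathcal R_I\psi$ is a sum of terms $\pa\psi_J$, $|J|\le|I|-9$, multiplied by symbols of size $r^{-2}\ell$. Indeed, a commutator replaces $\Omega$ by $\pa\pa^{\le1}$, and $S$ by $\pa\pa^{\le1}$ or $\pa\Omega$.

\subsection{The norms and the known estimates}\label{sec:known}
On a given time interval, with $R$ running over dyadic numbers, let
\begin{gather*}
\|f\|_{LE}=\sup_R\|r^{-1/2}f\|_{L^2L^2(r\sim R)},\qquad \|f\|_{LE^*}=\sum_R\|r^{1/2}f\|_{L^2L^2(r\sim R)},\\
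\|\psi\|_{LE^1}=\|\pa\psi\|_{LE}+\|r^{-1}\psi\|_{LE},\\
\|\psi\|_X=\|\pa\psi\|_{L^\infty L^2}+\|1_{|r-3|\ge1/4}\,\pa\psi\|_{LE}+\|r^{-1}\psi\|_{LE},\\
\|F\|_Y=\inf_{F=F_1+F_2}\big(\|F_1\|_{L^1L^2}+\|\pa^{\le1}F_2\|_{LE^*}\big).
\end{gather*}
We write $X[T]$, $Y[T]$ and $LE^1[T]$ when the interval is $[t_0,T]$.

\begin{theorem}[{\cite[Theorem 1]{LT20}}]\label{LT}
Let $|a|$ and $\ep$ be small. Suppose that $h=g^{-1}-g_K^{-1}$ satisfies $|h|+r|\pa h|\le\ep r^{-1/2}$, and that for $|r-3|\le1/4$
\[
|\pa^{\le5}h|\le\ep,\qquad |h|+|\pa h|\le\kappa_1(t)\le\ep t^{-1/2},\qquad|\pa_th|\le\kappa_0(t)\le\ep t^{-1}.
\]
Then, with a constant independent of $t_0$, $T$ and $\ep$,
\[
\|\psi\|_{X[T]}^2\les\|\pa\psi(t_0)\|_{L^2}^2+\int_{t_0}^T(\kappa_0+\kappa_1^2)\|\pa\psi\|_{L^2}^2\,dt+\|\Box_g\psi\|_{Y[T]}^2 .
\]
\end{theorem}

In \cite{LT20} the left side is a stronger microlocal norm, and the source appears in a bilinear term. That term is bounded by $\|\Box_g\psi\|_Y$ times the stronger norm, which gives the form above.

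On exact Kerr with small $a$ we also use the nondegenerate estimate with a loss of derivatives \cite[Theorem 4.5]{TT}, \cite{MTT}. For $k\le N$,
\[
\|\pa^{\le k}\psi\|_{LE^1[T]}\les\|\pa\pa^{\le k+2}\psi(t_0)\|_{L^2}+\|\pa^{\le k+2}P_0\psi\|_{LE^*}.
\]
We apply this to $\Omega^jS^k\psi$. By \eqref{comm2} and induction on $n$ we get, as in \cite[Section 2]{MTT},
\begin{equation}\label{kerr}
\|\psi_{\le n}\|_{LE^1[T]}\les\|\pa\psi_{\le n+2}(t_0)\|_{L^2}+\|(P_0\psi)_{\le n+2}\|_{LE^*}.
\end{equation}

Finally we need the elementary inequalities
\begin{gather}
\|d^{-1}\psi\|_{L^2}\les\|\pa_r\psi\|_{L^2},\qquad |\psi|\les r^{-1}q^{1/2}\|\pa\psi_{\le20}(t)\|_{L^2},\label{hardy}\\
|\psi(T,x)|\les T^{-1/2}\|\psi_{\le40}\|_{LE^1[T/2,T]}.\label{sob}
\end{gather}
The first is Hardy's inequality. The second follows by integrating in $r$ from $q=1$ and using the Sobolev inequality on the sphere. For \eqref{sob} with $r\ge8$, use the Sobolev inequality in each of the variables $s\in[1/2,1]$, $r'\in[r,2r]$, $\omega'\in\mathbb S^2$ for $\psi(sT,sr'\omega')$. For $r\le8$, use $t\pa_t=S-r\pa_r$ and the usual Sobolev inequality.

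\subsection{The bootstrap assumption}
Let $E_n(t)=\|\pa u_{\le n}(t)\|_{L^2}$ and $E_{-1}=0$. We assume on a time interval $[t_0,T_*]$ that
\begin{equation}\label{boot}
E_N(t)+\|u_{\le N-3}\|_{LE^1[t]}\le\ep\,t^\eta .
\end{equation}
The even integer $N$ is chosen first, then $\eta$, then $a_0$, and $\ep$ last. Implicit constants never depend on $\ep$ or $T_*$. We name a weak and a strong pointwise bound:
\begin{align*}
\mathrm W(\tau,n):&\quad |u_{\le n}|\les\ep t^{-1+\tau}q^{1/2};\\
\mathrm S(\tau,n):&\quad |u_{\le n}|+d|\pa u_{\le n}|+d^2|\pa^2u_{\le n}|\les\ep t^{-1+\tau},\quad\text{and}\quad|\pa u_{\le n}|\les\ep t^{-3/2+\tau}\ \text{ for }r\le t/2 .
\end{align*}
By \eqref{sob} when $r\le t/2$ and $t\ge2t_0$, and by \eqref{hardy} otherwise, \eqref{boot} implies $\mathrm W(\eta,N-43)$.

\subsection{The commuted equation}

\begin{lemma}\label{prod}
Let $n\le N$.

(a) If $|u_{\le n}|\le1$, then $|(P_0u)_{\le n}|\les|u_{\le n}|\big(|\pa^2u_{\le n}|+r^{-1}|\pa u_{\le n}|\big)+|\pa u_{\le n}|^2$.

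(b) Assume $\mathrm S(\tau,N/2)$. Then $\|(P_0u)_{\le n-1}\|_{L^2}\les\ep t^{-1+\tau}E_n$. For temporal $I$ with $|I|=n$,
\begin{equation}\label{commuted}
Pu_I=Vu_I+B^\alpha\pa_\alpha u_I+G_I+H_I+\mathcal R_Iu,
\end{equation}
where
\begin{gather*}
|V|\les|\pa^2u|+r^{-1}|\pa u|+|\pa u|^2,\qquad |B|\les|\pa u|,\\
|G_I|\les|\pa u||\pa u_{\le n}|,\qquad\|H_I\|_{L^2}\les\ep t^{-1+\tau}E_{n-1}.
\end{gather*}
We have $G_I=0$ if $I$ contains no $\pa_t$. If $|u_{\le n}|\le1$, then also $|H_I|\les(|u_{\le n-1}|+|\pa u_{\le n-1}|)|\pa u_{\le n-1}|$.
\end{lemma}

\begin{proof}
By \eqref{P} and the Leibniz rule, $(P_0u)_I$ is a sum of bounded functions times
\[
u_{J_1}\cdots u_{J_p}\,\pa^2u_K,\qquad r^{-1}u_{J_1}\cdots u_{J_p}\,\pa u_K,\qquad u_{J_1}\cdots u_{J_{p-1}}\,\pa u_K\,\pa u_{K'} .
\]
Here $p\ge1$, and the orders of the indices add up to at most $|I|$. This gives (a).

For (b), at most one index has order greater than $N/2$. If the largest index is some $J_l$, then the differentiated factors contribute $O(\ep t^{-1+\tau}d^{-2})$, and we use Hardy's inequality. Otherwise another factor is $O(\ep t^{-1+\tau})$. This gives the first bound.

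Now use \eqref{comm2}. The terms in which all vector fields fall on a differentiated factor go into $Pu_I$ and $B^\alpha\pa_\alpha u_I$. Those in which they all fall on an undifferentiated $u$ form $Vu_I$. A term containing $\pa^2u_K$ with $|K|=n-1$ arises only when exactly one $\pa_t$ falls on $h^{\alpha\beta}(u,x)$. Since the coefficients are stationary, it has a factor $\pa_tu$. These terms form $G_I$. In the remaining terms all indices have order at most $n-1$, and $|K|\le n-2$ in $\pa^2u_K$. They form $H_I$ and are estimated as above.
\end{proof}

\section{Pointwise decay estimates}

In this section and the next, $\psi_\bullet$ stands for $\psi_{\le m}$, where $m$ may drop by an absolute constant at each of finitely many steps. In this section $A\lap A'$ means $A\les t^{C\tau}A'$ with an absolute constant $C$. Since $\tau>0$, this absorbs logarithms.

\subsection{The gain for derivatives}
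Let $Z$ stand for $\Omega$ or $S$. For a point $(t,r\omega)$ let $J=\{(t,r'\omega):r\le r'\le r+d/2\}$. Each of $r$, $q$, $d$ is constant on $J$ up to a factor of $2$. The next lemma is a fixed time variant of estimates in \cite{KS,MTT}.

\begin{lemma}\label{flat}
We have $d|\pa\psi|+d^2|\pa^2\psi|\les\sup_J\big(|Z^{\le3}\psi|+td^2q^{-1}|Z^{\le1}\Box\psi|\big)$.
\end{lemma}

\begin{proof}
Let $\phi=r\psi$. From $t\pa_t=S-r\pa_r$ we obtain
\[
\pa_r\big[(t^2-r^2)\pa_r\phi+2rS\phi\big]=t^2r\Box\psi+S^2\phi+S\phi-t^2r^{-2}\Delta_\omega\phi .
\]
Put $\Lambda=\sup_J(|Z^{\le2}\psi|+td^2q^{-1}|\Box\psi|)$. Since $td^2\les qr^2$, the right side is $O(tqrd^{-2}\Lambda)$. Also $rS\phi=O(tqrd^{-1}\Lambda)$. By the mean value theorem, $|\pa_r\phi|\les rd^{-1}\Lambda$ at some point of $J$. Integrating from that point gives $d|\pa_r\psi|\les\Lambda$. The same bound holds for $\pa\psi$, because
\begin{equation}\label{other}
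|\pa\psi|\les|\pa_r\psi|+d^{-1}|Z\psi|.
\end{equation}

Differentiating $S\psi$ in $t$ and $r$, and eliminating $\psi_{rr}$ by means of $\Box\psi$, we get
\[
|t\psi_{tt}+r\psi_{tr}|+|t\psi_{tr}+r\psi_{tt}|\les|\pa Z^{\le1}\psi|+r|\Box\psi|.
\]
Solving for $\psi_{tt}$ and $\psi_{tr}$ yields the Klainerman--Sideris inequality
\[
|\pa^2\psi|\les d^{-1}|\pa Z^{\le1}\psi|+tq^{-1}|\Box\psi|.
\]
It remains to apply the first order bound to $Z^{\le1}\psi$.
\end{proof}

\begin{lemma}\label{gain}
Let $b\in\{0,1/2\}$ and $A=\ep t^{-1}q^b$. If $|u_\bullet|\lap A$, then $d|\pa u_\bullet|+d^2|\pa^2u_\bullet|\lap A$.
\end{lemma}

\begin{proof}
Suppose that $d^2|\pa^2u_\bullet|\lap Ad^m$, which is trivially true for $m=2$. Interpolation on $J$ and \eqref{other} give $d|\pa u_\bullet|\lap Ad^{m/2}$. By \eqref{comm1} and Lemma \ref{prod}(a),
\[
|\Box u_\bullet|\lap Ar^{-2}+A^2d^{m-2}.
\]
Since $td^2\les qr^2$ and $tA/q\le d^{-1/2}$, Lemma \ref{flat} gives $d|\pa u_\bullet|+d^2|\pa^2u_\bullet|\lap A+Ad^{m-1/2}$. After four steps we reach $m=0$.
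\end{proof}

\subsection{The improved decay}

\begin{prop}\label{decay}
There is an absolute constant $C_0$ such that $\mathrm W(\tau,n)$ implies $\mathrm S(C_0\tau,n-C_0)$ for small $\tau>0$.
\end{prop}

\begin{proof}
For $t$ bounded in terms of $t_0$ there is nothing to prove. Let $\tilde u$ be $u$ multiplied by a cutoff in $r$ and a cutoff in $t$. We choose them so that $\tilde u$ vanishes for $r\le4$ and near $t=t_0$, and $\tilde u=u$ when $r\ge5$ and $t\ge t_0+1$. Let $f=\Box\tilde u$. Take $\chi$ with $\chi(y)=0$ for $y\le1/8$ and $\chi(y)=1$ for $y\ge1/4$. On $\mathbb R^3$ we have $\tilde u=w+z$, where $w$ and $z$ are the forward solutions of
\[
\Box w=\chi(r/t)f,\qquad\Box z=(1-\chi(r/t))f .
\]
These equations may be commuted with all our vector fields.

\emph{The function $w$.} By Lemma \ref{gain}, Lemma \ref{prod}(a) and \eqref{comm1}, we have $|f_\bullet|\lap\ep t^{-2}q^{-1}$ for $r\ge t/8$. We compare with the solution for the radial majorant of the source. This gives
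\begin{equation}\label{w}
|w_\bullet|\lap\frac\ep r\iint_{1\le s-\varrho\le t-r\le s+\varrho\le t+r}\frac{d\varrho\,ds}{(s+\varrho)(s-\varrho)}\les\frac{\ep\log^2t}{t}.
\end{equation}
In $r<t/8$ every $\psi=S^jw_I$ solves $\Box\psi=0$, that is,
\[
\big(t^2\Delta-r^2\pa_r^2-2r\pa_r\big)\psi=(S^2-S-2r\pa_rS)\psi .
\]
At fixed $t$ the left side is uniformly elliptic in the variable $x/t$. Interior regularity bounds $\psi$ in $H^{k+1}$ on a ball by $S^{\le2}\psi$ in $H^k$ on a larger ball. Three such steps, together with \eqref{w} and $t\pa_t=S-r\pa_r$, give
\begin{equation}\label{dw}
|\pa w_\bullet|\lap\ep t^{-2}\qquad\text{for }r\le t/16 .
\end{equation}

\emph{The function $z$.} Suppose that for some $\theta\in\{1/2,1\}$ we know
\begin{equation}\label{theta}
|u_\bullet|+r|\pa u_\bullet|+r^2|\pa^2u_\bullet|\lap\ep t^{-\theta}\qquad\text{for }r\le t/2 .
\end{equation}
For $\theta=1/2$ this is Lemma \ref{gain}. Then $|f_\bullet|\lap\ep r^{-2}t^{-\theta}(r^{-1}+t^{-1/2})$ for $r\le t/4$. In Kirchhoff's formula for $z(t,x)$, the source is evaluated at points $(s,y)$ with $s=t-|x-y|$ and $4\le|y|\le s/4$. For these points $s\approx q$, so
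\begin{equation}\label{z}
|z_\bullet|\lap\ep q^{-\theta}\int_{4\le|y|\les q}\frac{|y|^{-3}+q^{-1/2}|y|^{-2}}{|x-y|}\,dy\lap\ep q^{-\theta}\big(r^{-1}+q^{1/2}t^{-1}\big).
\end{equation}
By Lemma \ref{flat}, $r|\pa z_\bullet|$ obeys the same bound for $r\le t/16$. Hence $v=u-w=z+(u-\tilde u)$ satisfies
\begin{equation}\label{v}
\big\||\pa v_\bullet|+r^{-1}|v_\bullet|\big\|_{L^2(r\le t/16)}\lap\ep t^{-\theta}.
\end{equation}

\emph{The region near the black hole.} In $r\le t/16$ we have $P_0v=P_0u-(P_0-\Box)w$. So $|(P_0v)_\bullet|\lap\ep r^{-2}t^{-2\theta}$ there, by \eqref{theta} and \eqref{dw}. Fix a large $T\le T_*$. Let $\zeta$ be a cutoff in $t/T$ and $r/t$ that is supported in $\{t\ge T/4,\ r\le t/16\}$ and equals $1$ on $\{t\ge T/2,\ r\le t/32\}$. Then
\[
|([P_0,\zeta]v)_\bullet|\les T^{-1}(|\pa v_\bullet|+r^{-1}|v_\bullet|).
\]
For functions supported in $r\le T$ we have $\|\cdot\|_{LE^*}\les T\|\cdot\|_{L^\infty L^2}$. Thus \eqref{kerr} and \eqref{v} give
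\[
\|(\zeta v)_\bullet\|_{LE^1[T]}\les\ep T^{C\tau}\big(T^{1/2-2\theta}+T^{-\theta}\big)\les\ep T^{C\tau-\theta}.
\]
By \eqref{sob},
\begin{equation}\label{vfinal}
|v_\bullet|\lap\ep t^{-1/2-\theta}\qquad\text{for }r\le t/32 .
\end{equation}

Take $\theta=1/2$. By \eqref{w}, \eqref{z} and \eqref{vfinal}, we have $|u_\bullet|\lap\ep t^{-1}$ everywhere. Lemma \ref{gain} with $b=0$ gives the first bound in $\mathrm S$, and hence \eqref{theta} with $\theta=1$. Now \eqref{dw} and \eqref{vfinal} with $\theta=1$ give $|\pa u_\bullet|\lap\ep t^{-3/2}$ for $r\le t/32$. For $t/32\le r\le t/2$ this follows from the first bound.
\end{proof}

\section{Sharp estimates close to the light cone}

In this section we assume $\mathrm S(\tau,n_1)$, where $n_1\ge N/2$ and $\tau$ is small in terms of $N$. We work in $r\ge t/2$, where $d=q$. Let $L_0=\pa_t+\pa_r$, and let $\bpa$ stand for $L_0$ and $r^{-1}\Omega$. Since $rL_0=S-q\pa_t$, we have
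\begin{equation}\label{good}
\pa_\alpha=q_\alpha\pa_t+O(1)\bpa,\qquad|\bpa u_\bullet|\les\ep t^{-2+\tau},\qquad |L_0^2(ru_\bullet)|\les\ep t^{-2+\tau}.
\end{equation}
For the last bound, write $L_0(r\psi)=\psi+S\psi-q\psi_t$ and use $|L_0\psi_t|\les t^{-1}(|S\psi_t|+q|\psi_{tt}|)$.

\subsection{The characteristics}
Let $h^{qq}=h^{\alpha\beta}(u,x)q_\alpha q_\beta$. Take $\chi$ with $\chi(y)=0$ for $y\le1/2$ and $\chi(y)=1$ for $y\ge3/4$, and put
\[
L=\pa_t+\lambda\pa_r,\qquad\lambda=1+\tfrac12\chi(r/t)h^{qq}.
\]
Define $\rho$ by $L\rho=0$, with $\rho=q$ for $r\le t/2$ and for $t=t_0$. On the support of $u$ we have $1\le\rho\le t$. Integrating $Lq=1-\lambda$ gives $|q-\rho|\les\ep t^\tau$.

Let $\nu=-\pa_r\rho$. Then $L\log\nu=-\pa_r\lambda$, so $\nu>0$. In the coordinates $(t,\rho,\omega)$ the field $L$ is the time derivative, so it commutes with $\pa_\rho=-\nu^{-1}\pa_r$.

\begin{lemma}\label{transport}
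For $r\ge3t/4$ and $\psi=u_I$, $|I|\le n_1-C$, we have $2L(r\psi_t)=-rP\psi+O(\ep t^{-2+2\tau})$.
\end{lemma}

\begin{proof}
We have $-r\Box\psi=2L_0(r\psi_t)-L_0^2(r\psi)-r^{-1}\Delta_\omega\psi$. By \eqref{good},
\[
-rh^{\alpha\beta}\pa_\alpha\pa_\beta\psi=h^{qq}\pa_r(r\psi_t)+O\big(|u|(r|\bpa\pa\psi|+|\pa\psi|)\big).
\]
All terms other than $2L_0(r\psi_t)$ and $h^{qq}\pa_r(r\psi_t)$ are $O(\ep t^{-2+2\tau})$. So are $rh^\alpha\pa_\alpha\psi$ and, by \eqref{comm1}, $r(P_0-\Box)\psi$.
\end{proof}

\subsection{The sharp decay estimates}

\begin{prop}\label{sharp}
For $r\ge t/2$ we have $t^{-C\ep}\le\nu\le t^{C\ep}$, $t^{-C\ep}\le\rho/q\le t^{C\ep}$, $|\pa\rho|\les t^{C\ep}$, and
\begin{gather}
|\pa u|\les\ep t^{-1},\qquad|\pa^2u|+r^{-1}|\pa u|+|\pa u|^2\les\ep t^{-1}\nu\rho^{-7/4},\label{sharp1}\\
|\pa_\rho\log\nu|\les\ep\rho^{-7/4}\log t .\label{sharp2}
\end{gather}
For $r\ge3t/4$, the covector $d\rho+t^{-3/2}dt$ is timelike for $g$ and has the time orientation of $dt$. Finally, $\mathrm W(\tau',n_1-C_1)$ holds for every fixed $\tau'>0$ if $\ep$ is small. Here $C_1$ is an absolute constant.
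\end{prop}

\begin{proof}
The set $\mathcal W=\{\rho^2\le t\}$ lies in $r\ge3t/4$. Outside $\mathcal W$, and on its past boundary, we have $t\les\rho^2$ and $q\approx\rho$. There $\mathrm S$ gives
\begin{equation}\label{outside}
t|\pa u_\bullet|+t\rho|\pa^2u_\bullet|\les\ep\rho^{-1+2\tau}.
\end{equation}
Inside $\mathcal W$ we integrate along $L$, starting from the time $\max(\rho^2,t_0)$.

\emph{First derivatives.} By \eqref{null} we have $q_\alpha q_\beta Q^{\alpha\beta}=O(r^{-1}+|u|)$, so $r|Pu|\les\ep t^{-2+3\tau}$. Lemma \ref{transport} gives $|L(ru_t)|\les\ep t^{-2+3\tau}$. By \eqref{outside} and \eqref{good},
\begin{equation}\label{first}
|\pa u|\les\ep t^{-1}\rho^{-1+2\tau}.
\end{equation}
Since $|\pa_r\lambda|\les|\pa u|+|u|/t$, it follows that $|\log\nu|\les\ep\rho^{-3/4}\log t$. This proves the bounds for $\nu$, and shows that $\nu\approx1$ when $t\les\rho^2$. Integrating in $r$ from $q=\rho=1$ gives the bounds for $\rho/q$.

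\emph{Second derivatives.} We differentiate \eqref{P} in $t$ and use \eqref{good} and \eqref{null}. In $\mathcal W$ this gives
\[
Pu_t=-(\pa_th^{qq})u_{tt}+O(\ep t^{-3+3\tau}).
\]
Moreover $\frac12\pa_th^{qq}=-\pa_r\lambda+L_0\lambda=L\log\nu+O(\ep t^{-2+\tau})$. Hence Lemma \ref{transport} gives
\[
|L(ru_{tt}/\nu)|\les\ep t^{-2+4\tau},
\]
and so $r|u_{tt}|\les\ep\nu\rho^{-2+8\tau}$. In $\mathcal W$ the other second derivatives are controlled by \eqref{good}, since $t^{-1+\tau}\les\nu\rho^{-7/4}$ there. Together with \eqref{outside} and \eqref{first} this proves \eqref{sharp1}.

Next, $L\pa_\rho\log\nu=\nu^{-1}\pa_r^2\lambda$, and
\[
|\pa_r^2\lambda|\les|\pa^2u|+|\pa u|^2+t^{-1}|\pa u|+t^{-2}|u|\les\ep t^{-1}\nu\rho^{-7/4}.
\]
Since $\pa_\rho\log\nu$ vanishes for $r\le t/2$ and for $t=t_0$, we obtain \eqref{sharp2}.

\emph{The eikonal equation.} From $L\Omega\rho=\nu\,\Omega\lambda$ we get $|\Omega\rho|\les\ep t^{2\tau}$. Therefore
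\[
d\rho=\nu(\lambda\,dt-dr)+O(\ep t^{-1+2\tau}).
\]
For $r\ge3t/4$ we have $1-\lambda^2+h^{qq}=O(|u|^2)$. By \eqref{P0} it follows that
\[
|g^{-1}(d\rho,d\rho)|\le Ct^{-7/4},\qquad g^{-1}(d\rho,dt)\le-\nu/2,
\]
with an absolute constant $C$ if $\ep$ is small. As $t_0$ is large, $d\rho+t^{-3/2}dt$ is timelike with the stated orientation.

\emph{Higher derivatives.} We show by induction on $n\le n_1-C_1$ that
\begin{equation}\label{high}
|u_{\le n}|+\rho|\pa u_{\le n}|\les\ep t^{-1+C\ep}\rho^{C\tau},
\end{equation}
where the constant multiplying $\tau$ depends only on $n$. The bound for $u_{\le n}$ follows from that for $\pa u_{\le n}$ by integration in $r$. For $n=0$ use \eqref{first}.

Assume \eqref{high} for $n-1$. Let $U_I=r\pa_tu_I$, and let $U$ be the sum of $|U_I|$ over temporal $I$ with $|I|\le n$. By \eqref{good},
\[
|\pa u_{\le n}|\les t^{-1}U+\ep t^{-2+\tau}.
\]
Lemmas \ref{prod}(b) and \ref{transport} and \eqref{sharp1} give, in $\mathcal W$,
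\[
|LU_I|\les\ep t^{-1}U+\ep\nu\rho^{-7/4}|u_I|+\ep^2t^{-1+C\ep}\rho^{-m}+\ep t^{-2+2\tau}.
\]
Here $m=1-C\tau$, and we may assume $1/2\le m\le1-2\tau$. Put $\Lambda(t)=\sup\rho^mU/\nu$, the supremum being over $r\ge t/2$. Since $|dr|=d\rho/\nu$,
\[
|u_I|\les t^{-1}\rho^{1-m}\Lambda+\ep qt^{-2+\tau}.
\]
Using $|L\log\nu|\les\ep/t$ and $\rho\le t^{1/2}$, we obtain
\[
\rho^m|L(U_I/\nu)|\les\ep t^{-1}\Lambda+\ep^2t^{-1+C\ep}+\ep t^{-5/4}.
\]
By \eqref{outside} and Gr\"onwall's lemma, $\Lambda\les\ep t^{C\ep}$. This proves \eqref{high}.

Since $\tau$ is small in terms of $N$, \eqref{high} implies $\mathrm W(\tau',n_1-C_1)$ for $r\ge t/2$. For $r\le t/2$ that bound is contained in $\mathrm S(\tau,n_1)$.
\end{proof}

\section{A local energy estimate for the linearized equation}

We keep the assumptions of Section 4, so that $|\pa u|\les\ep/t$ everywhere. Define
\[
\|\psi\|_{X_p}=\sup_{T\le T_*}T^{-p}\|\psi\|_{X[T]},\qquad\|F\|_{Y_p}=\sup_{T\le T_*}T^{-p}\|F\|_{Y[T]}.
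\]

\begin{prop}\label{lin}
Let $0<\gamma\le p\le1$. Let $|a|$ be small in terms of $\gamma$ only, and let $\ep$ be small. Suppose that
\[
P\psi=V\psi+B^\alpha\pa_\alpha\psi+F,
\]
where $|B|\les\ep/t$ and
\[
|V|\les\ep t^{-1}\nu\rho^{-7/4}\ \text{ for }r\ge t/2,\qquad|V|\les\ep t^{-3/4}r^{-2}\ \text{ for }r\le t/2 .
\]
Then
\[
\|\psi\|_{X_p}\les\|\pa\psi(t_0)\|_{L^2}+\|F\|_{Y_{p-\gamma}}.
\]
If $V=0$, then $Y_{p-\gamma}$ may be replaced by $Y_p$.
\end{prop}

\begin{proof}
Choose $0<\sigma\ll\gamma^3$, and then $|a|,\ep\ll\sigma$. In this proof $C$ is an absolute constant, while $C'$ may depend on all parameters except $\ep$ and $T$. Define
\[
W=t^{\sigma/\sqrt\rho},\qquad\mathcal E(t)^2=\int_{r\ge5/2}W|\pa\psi|^2dx .
\]
Then $1\le W\le t^\sigma$, and $W\le2$ for $r\le t/2$. If $V=0$ we take $W=1$ instead.

\emph{The potential.} For $r\ge t/2$, \eqref{sharp2} gives
\[
\pa_\rho\log(\nu W)\le\big(C'\ep\rho^{-7/4}-\tfrac\sigma2\rho^{-3/2}\big)\log t\le0 .
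\]
Since $\psi$ vanishes at $\rho=1$, the Cauchy--Schwarz inequality yields
\[
\nu W|\psi|^2\le\rho\int_1^\rho\nu W|\pa_\rho\psi|^2\,d\rho'\le\rho\int_{t/2}^tW|\pa_r\psi|^2\,dr .
\]
We multiply by $\rho^{-7/2}$ and integrate in $\rho$ and $\omega$. This gives the first of the bounds
\begin{equation}\label{poinc}
\|W^{1/2}V\psi\|_{L^2(r\ge t/2)}\le C'\ep t^{-1}\mathcal E,\qquad\|1_{r\le t/2}V\psi\|_{L^1L^2}\le C'\ep\|\psi\|_X .
\end{equation}
The second holds because $t^{-3/4}$ is square integrable and $\|r^{-2}\psi\|_{L^2L^2}\les\|r^{-1}\psi\|_{LE}$.

\emph{The weighted energy identity.} Let $K=\pa_t-\sigma\chi(r)\pa_r$, where $\pa_r$ is taken in ingoing Eddington--Finkelstein coordinates. Here $0\le\chi\le1$, $\chi=1$ for $r\le9/4$ and $\chi=0$ for $r\ge5/2$. In Schwarzschild, $K$ has squared length $-(1-2/r)-2\sigma\chi$. So $K$ is future timelike for $r\ge2-\sigma$, and the surface $r=2-\sigma$ is spacelike. Both properties persist for $g$, since $|a|,\ep\ll\sigma$.

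Let $\mathbb T$ be the energy momentum tensor of $\psi$ for $g$. We integrate
\[
\nabla^\alpha(W\,\mathbb T_{\alpha\beta}K^\beta)=W\,\Box_g\psi\cdot K\psi+W\,\mathbb T^{\alpha\beta}\nabla_\alpha K_\beta+\mathbb T(K,\nabla W)
\]
over $\{t_0\le t\le T,\ r\ge2-\sigma\}$. The flux through $r=2-\sigma$ is nonnegative, and the energy at time $T$ is at least $C^{-1}\mathcal E(T)^2$. We need a lower bound for the right side.

The deformation tensor of $K$ is bounded by $C'\ep/t+C\sigma1_{r\le5/2}$. Next,
\[
\nabla W=\sigma W\big(\rho^{-1/2}t^{-1}\nabla t-\tfrac12\rho^{-3/2}\log t\,\nabla\rho\big).
\]
For $r\le3t/4$ we have $\rho\approx t$, so $|\nabla W|\le C\sigma W/t$. For $r\ge3t/4$, the vector $-\nabla\rho-t^{-3/2}\nabla t$ is future timelike by Proposition \ref{sharp}. Hence $\mathbb T(K,-\nabla\rho)\ge-Ct^{-3/2}|\pa\psi|^2$ there. In both regions
\[
\mathbb T(K,\nabla W)\ge-C\sigma t^{-1}W|\pa\psi|^2 .
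\]

In $\Box_g\psi$, the first order terms are $O(\ep/t)\pa\psi$ by \eqref{Pg}, and $V\psi$ is estimated by \eqref{poinc}. The contribution of $F$ is at most $C'T^\sigma\|F\|_{Y[T]}\|\psi\|_{X[T]}$. This is immediate except for the part of $F_2$ near $r=3$. There $K=\pa_t$, and we integrate by parts in $t$, bounding the boundary terms by the trace inequality. (If $T\le t_0+1$, we put that part in $L^1L^2$ instead.) With $D=\|\pa\psi(t_0)\|_{L^2}$ we arrive at
\begin{equation}\label{en}
\mathcal E(T)^2\le C\sigma\int_{t_0}^T\big(\mathcal E^2+\|\pa\psi\|_{L^2}^2\big)\frac{dt}t+C\sigma\|\psi\|_{X[T]}^2+C'\big(D^2+T^{2\sigma}\|F\|_{Y[T]}^2\big).
\end{equation}
The factor $T^{2\sigma}$ is absent when $W=1$.

\emph{The interior estimate.} Let $\zeta$ be a function of $r/t$ that equals $1$ for $r\le t/8$ and vanishes for $r\ge t/4$. Cutting off $g^{-1}-g_K^{-1}$ in $r/t$, we obtain a metric $\tilde g$ that equals $g$ for $r\le t/4$ and $g_K$ for $r\ge t/2$. By $\mathrm S$, it satisfies the hypotheses of Theorem \ref{LT} with
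\[
\kappa_1=C'\ep t^{-3/4},\qquad\kappa_0=C'\ep t^{-5/4}.
\]
Thus $\int(\kappa_0+\kappa_1^2)\,dt\le C'\ep$, and the corresponding term can be absorbed.

By Hardy's inequality in $r\ge t/8$,
\[
\|[\Box_g,\zeta]\psi\|_{L^2}\le Ct^{-1}\mathcal E,\qquad\|(1-\zeta)\psi\|_{X[T]}\le C\sup_{t\le T}\mathcal E .
\]
The second bound uses that $(1-\zeta)\psi$ meets the shell $r\sim R$ only for $t\le CR$. We apply Theorem \ref{LT} to $\zeta\psi$ and use \eqref{poinc}. This gives
\begin{equation}\label{int}
\|\psi\|_{X[T]}\le C\sup_{t\le T}\mathcal E+C\int_{t_0}^T\big(\mathcal E+\sigma\|\pa\psi\|_{L^2}\big)\frac{dt}t+C'\big(D+\|F\|_{Y[T]}\big).
\end{equation}

\emph{Conclusion.} Let $\mathcal E_p=\sup t^{-p}\mathcal E(t)$. Let $\Lambda=D+\|F\|_{Y_{p-\sigma}}$, with $Y_p$ in place of $Y_{p-\sigma}$ if $V=0$. Since $p\ge\gamma\gg\sigma$, \eqref{int} and \eqref{en} give
\[
\|\psi\|_{X_p}\le C\gamma^{-1}\mathcal E_p+C'\Lambda,\qquad\mathcal E_p^2\le C\sigma\gamma^{-1}\big(\mathcal E_p^2+\|\psi\|_{X_p}^2\big)+C'\Lambda^2 .
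\]
As $\sigma\ll\gamma^3$, we conclude that $\|\psi\|_{X_p}\le C'\Lambda$.
\end{proof}

\section{Higher order energies and global existence}

\subsection{Elliptic estimates and the red shift}
Let $E_n^{\mathrm t}$ be the part of $E_n$ that comes from temporal indices.

\begin{lemma}\label{reg}
Assume $\mathrm S(\tau,N/2)$, and let $|a|$ be small in terms of $N$. Then for $n\le N$
\[
\sup_{t\le T}E_n\les E_n(t_0)+\sup_{t\le T}\big(E_n^{\mathrm t}+E_{n-1}\big).
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be $C'$ times the right side, plus $(|a|+C'\ep)\sup_{t\le T}E_n$. Fix $\psi=\Omega^jS^ku$ of order $n-i$, with $i\ge1$. It suffices to bound $\|\pa^{i+1}\psi\|_{L^2}$ by $\Lambda$, with a constant depending only on $N$.

By \eqref{comm2} and Lemma \ref{prod}(b), $\|\pa^{\le i-1}P_0\psi\|_{L^2}\les\Lambda$. The spatial part of $P_0$ is uniformly elliptic for $r\ge2+\delta_0/2$. So for $2+\delta_0/2\le r'<r''$,
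\[
\|\pa^2\phi\|_{L^2(r\ge r'')}\les\|\pa\pa_t\phi\|_{L^2(r\ge r')}+\|P_0\phi\|_{L^2}+\|\pa\phi\|_{L^2}.
\]
We apply this to $\phi=\pa^{i-1}\psi$ and argue by induction on the number of spatial derivatives. This gives the desired bound in $r\ge2+\delta_0$.

Near the horizon we use the ingoing coordinates $(v,r,\omega)$, in which the Schwarzschild operator has principal part $(1-2/r)\pa_r^2+2\pa_v\pa_r+r^{-2}\Delta_\omega$. We follow the red shift argument of \cite[Section 3.3]{DR}. There is a stationary future timelike field $\mathcal Y=-y_1(r)\pa_r+y_2(r)\pa_v$, with $y_1>0$ near $r=2$, such that on Schwarzschild
\[
\mathbb T^{\alpha\beta}[\phi]\nabla_\alpha\mathcal Y_\beta\gtrsim|\pa\phi|^2\qquad\text{for }|r-2|\le\delta_0 .
\]
This fixes $\delta_0$. The inequality persists for $g$.

Let $\phi=\pa_r^m\pa_v^{m'}\Omega^l\psi$ with $m+m'+|l|=i$. We commute the equation for $\psi$, treating the difference between $\Box_g$ and the Schwarzschild operator as an error. This gives
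\[
\Box_g\phi=-2mr^{-2}\pa_r\phi+e,\qquad\|e\|_{L^2}\les\Lambda+\sum\|\pa\phi'\|_{L^2}.
\]
Here the norms are over $r\le2+2\delta_0$, and $\phi'$ runs over the analogous expressions with fewer than $m$ factors $\pa_r$. The nonlinear terms contain at most $n+1$ derivatives and are bounded by $\ep E_n$, as in Lemma \ref{prod}.

We use the multiplier $\mathcal Y$, cut off to zero on $2+\delta_0\le r\le2+2\delta_0$, where the desired bound is already known. The first term in the equation contributes
\[
2mr^{-2}\big(y_1|\pa_r\phi|^2-y_2\,\pa_r\phi\cdot\pa_v\phi\big).
\]
Its first part has the good sign. If $m\ge1$, then $\pa_v\phi$ is one of the $\pa\phi'$. Hence the energy $e_\phi$ of this multiplier satisfies
\[
e_\phi'+c\,e_\phi\les\Lambda^2+\sum\|\pa\phi'\|_{L^2}^2
\]
for some $c>0$. Induction on $m$ gives $e_\phi\les\Lambda^2$, which completes the proof.
\end{proof}

\subsection{Proof of the main theorem}
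Fix $N\ge2(43+2C_0+C_1)$. Choose $\eta\le1/10$ so small that $\tau=C_0\eta$ is admissible in Sections 4 and 5. Put $\gamma=\eta/(2N+3)$, and choose $a_0$ so that \eqref{kerr}, Proposition \ref{lin} and Lemma \ref{reg} apply.

Assume \eqref{boot}. Then $\mathrm W(\eta,N-43)$ holds, and Proposition \ref{decay} gives $\mathrm S(\tau,N-43-C_0)$. Apply Proposition \ref{sharp} with $\tau'=\min(\gamma,\delta)/C_0$, and then Proposition \ref{decay} again. We obtain
\begin{equation}\label{final}
\mathrm S(\min(\gamma,\delta),N/2).
\end{equation}

Let $p_n=2(n+1)\gamma$. We claim that
\begin{equation}\label{claim}
E_n(t)\les\ep_0t^{p_n},\qquad n\le N .
\end{equation}
At $t=t_0$ this follows from the equation and the compact support of the data.

First, if \eqref{claim} holds for some $m\geq3$, then
\begin{equation}\label{LElow}
\|u_{\le m-3}\|_{LE^1[T]}\les\ep_0T^{p_m+\gamma}.
\end{equation}
Indeed, by \eqref{final} and Lemma \ref{prod}(b), $(P_0u)_{\le m-1}$ has $L^2$ norm $O(\ep_0t^{-1+\gamma+p_m})$. It is supported in $r\le t$, so its $LE^*$ norm is $O(\ep_0\sum_{R\le T}R^{\gamma+p_m})$. Now \eqref{LElow} follows from \eqref{kerr}.

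Assume \eqref{claim} below order $n$, and let $I$ be temporal with $|I|=n$. By Lemma \ref{prod}(b), and by \eqref{LElow} with $m=n-5$,
\[
\|H_I\|_{L^1L^2}+\|\pa^{\le1}\mathcal R_Iu\|_{LE^*}\les\ep_0T^{p_{n-1}+\gamma}=\ep_0T^{p_n-\gamma}
\]
on $[t_0,T]$. (For $n<9$ we have $\mathcal R_I=0$.) We apply Proposition \ref{lin} to \eqref{commuted}, in two cases.

If $I$ contains no $\pa_t$, then $G_I=0$. The potential $V$ satisfies the hypotheses of Proposition \ref{lin} by \eqref{sharp1} and $\mathrm S$. Hence $\|u_I\|_{X_{p_n}}\les\ep_0$.

If $I$ contains $\pa_t$, then $|u_I|\le|\pa u_{\le n-1}|$, so $Vu_I$ obeys the same bound as $H_I$. Also $\|G_I\|_{L^2}\les\ep t^{-1}E_n$. The version of Proposition \ref{lin} without a potential gives
\[
\|u_I\|_{X_{p_n}}\les\ep_0+\ep\sup_{t\le T_*} t^{-p_n}E_n .
\]

By Lemma \ref{reg}, it follows that
\[
\sup_{t\le T_*} t^{-p_n}E_n\les\ep_0+\ep\sup_{t\le T_*} t^{-p_n}E_n .
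\]
For small $\ep$ this proves \eqref{claim}.

Since $p_N+\gamma=\eta$, \eqref{claim} and \eqref{LElow} bound the left side of \eqref{boot} by $C_*\ep_0t^\eta$, where $C_*$ is independent of $\ep$ and $T_*$. Taking $\ep=2C_*\ep_0$ improves \eqref{boot} by a factor of $2$. By the standard local theory and a continuity argument, the solution is global, smooth and unique. The decay estimates in Theorem \ref{main} are contained in \eqref{final} and \eqref{sharp1}. \qed

\end{document}
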